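\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Pp}{\mathrm{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Nc}{\mathcal{N}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{Belief propagation from uniformly random messages in the sparse block model: strong signal case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study belief propagation on the stochastic block model with two communities and edge probabilities $a/n$ and $b/n$. The initial messages are independent and of order one, for example uniformly distributed. This algorithm has been conjectured to have optimal accuracy. We prove the conjecture when $a/b$ stays in a compact subset of $(0,\infty)$ and $(a-b)^4/(a+b)^3$ exceeds a constant: the messages converge to a fixed point, and $\log n$ iterations suffice for optimal accuracy. The empirical distribution of the beliefs is treated as a small random perturbation of density evolution, escaping from an unstable orbit. The main estimate controls this perturbation at times longer than the typical distance in the graph.
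\end{abstract}

\section{Introduction}

Belief propagation (BP) is an iterative procedure that computes posterior marginals exactly on trees and is widely used on graphs with cycles. On sparse random graphs, its behavior over a bounded number of steps is described by a deterministic recursion for probability measures called \emph{density evolution}, see~\cite{MM}.

The stochastic block model with two symmetric communities is a basic example where that description is insufficient. If the initial messages know nothing about the communities, then density evolution predicts that they never will. Nevertheless, Decelle, Krzakala, Moore, and Zdeborov\'a~\cite{DKMZ} conjectured that BP started from random messages has the best possible accuracy whenever the signal-to-noise ratio $\lambda=(a-b)^2/(2(a+b))$ exceeds~$1$.

Their predictions about the model have been confirmed by means of other algorithms. Detection is possible exactly when $\lambda>1$, see \cite{MNS15}, \cite{Mas}, \cite{MNS18}, and it is achieved by linearizations of BP, see \cite{BLM}, \cite{AS}. Mossel, Neeman, and Sly~\cite{MNS16} attained the optimal accuracy for large $\lambda$ by applying BP locally to the output of another algorithm, and the work of Yu and Polyanskiy~\cite{YP} extends this to all $\lambda>1$. Recently, Hopkins, Hua, Mohanty, Rajaraman, and Steurer~\cite{HHMRS} proved that BP is optimal if it is initialized from the second eigenvector of the nonbacktracking matrix. Random initial conditions were treated in~\cite{CMV}, for colorings of certain regular graphs and messages superpolynomially close to the trivial fixed point, and in~\cite{LFW}, for approximate message passing with a dense Gaussian matrix. The problem of analyzing unmodified BP in the sparse block model from uniformly random messages was singled out in~\cite[Section~1.2]{MNS16}. To our knowledge, it has been open for every fixed pair $a,b$ above the threshold.

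Messages of order one raise a difficulty that is absent near the trivial fixed point. For large $\lambda$, most beliefs become nearly certain after one step, although half of them are wrong. The iteration is then strongly nonlinear for about $\log n/\log\lambda$ steps, so the nonbacktracking matrix does not describe it. This time exceeds the typical distance in the graph, so the tree approximation is not available either.

In this paper, we prove the conjecture for bounded ratios $a/b$, $b/a$ under the condition
\begin{equation}\label{eq:intro-cond}
(a-b)^4\ge C(a+b)^3 .
\end{equation}
In particular, it holds for every fixed ratio $a/b\neq1$ and every sufficiently large constant degree. We show that BP converges to a fixed point with optimal accuracy, and that the time $\tau_n$ at which the beliefs become correlated with the communities satisfies
\[
\frac{\log n}{\log\lambda}\le\tau_n\le\frac{\log n}{\log(\lambda/2)}.
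\]
We do not settle the conjecture between the threshold $\lambda=1$ and the range~\eqref{eq:intro-cond}.

The scheme of the proof comes from the work of Bakhtin and Pajor-Gyulai~\cite{BPG} on escapes of diffusions from unstable equilibria, which has its roots in~\cite{Kifer} and~\cite{Day}. There, variation of constants shows that the direction of escape is decided by a Gaussian variable collected in a vanishing neighborhood of the equilibrium. Later noise is negligible, and the deterministic dynamics carries the process away along the leading eigendirection. In our problem, the empirical distribution $m_t$ of labels and beliefs satisfies
\begin{equation}\label{eq:intro-rec}
m_{t+1}=Tm_t+\xi_t,
\end{equation}
where $T$ is density evolution and $\xi_t$ is a finite-size error playing the role of the noise. The uninformative orbit of $T$ is unstable, with leading multiplier close to $\gamma=\sqrt{2\lambda/\pi}$. Informally, the deviation from that orbit is $\gamma^t n^{-1/2}$ times a Gaussian variable, provided that $\xi_t$ grows more slowly than $\gamma^t n^{-1/2}$.

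The main new step is a bound of this kind. We let an adversary control the messages of a few vertices and estimate the damage that can be done. The damage is monotone in the controlled set. Hence we may hand the adversary a whole pool of potential neighbors of a vertex and draw the actual neighbors afterwards. This restores the independence needed for a recursion, and it does not require any neighborhood to be a tree.

Several other ingredients are borrowed. Removal of a vertex is the cavity method~\cite{MM}. Damage spreading in random networks goes back to~\cite{DP}, and amplification of a small bias by the square root of the degree is familiar from majority dynamics~\cite{KM}. Our final step adapts the core argument of \cite{AK} and~\cite{FMV}.

Section~\ref{sec:setting} contains the setting and the main result. In Section~\ref{sec:main}, we derive that result from an escape theorem and a trapping theorem. The escape theorem is proved in Section~\ref{sec:escape}, after the two terms of~\eqref{eq:intro-rec} are studied in Sections~\ref{sec:linear} and~\ref{sec:noise}. The trapping theorem is proved in Section~\ref{sec:ordered}.

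\section{Setting and main result}\label{sec:setting}

Fix $a,b>0$, and let $\sigma_1,\dots,\sigma_n$ be independent fair signs. Given these labels, the graph $G$ on $[n]=\{1,\dots,n\}$ contains each edge $\{i,j\}$ independently, with probability $a/n$ if $\sigma_i=\sigma_j$ and $b/n$ otherwise. We write $\partial i$ for the set of neighbors of $i$ and put
\[
d=\frac{a+b}2,\qquad\theta=\frac{a-b}{a+b},\qquad\lambda=d\theta^2,\qquad F(u)=\artanh(\theta u),\qquad\beta=F(1).
\]
Thus the edge probability is $d(1+\theta\sigma_i\sigma_j)/n$.

BP updates \emph{messages} $u_{i\to j}^t\in[-1,1]$ on directed edges and \emph{beliefs} $u_i^t\in[-1,1]$ on vertices. A value $u$ represents the probability $(1+u)/2$ of the label $+1$. In these variables, the equations of~\cite{DKMZ} read
\begin{equation}\label{eq:BP}
\begin{gathered}
x_i^{t+1}=\sum_{k\in\partial i}F(u^t_{k\to i})-h^t,\qquad h^t=\frac{d\theta}{n}\sum_{k=1}^n u_k^t,\\
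u_i^{t+1}=\tanh x_i^{t+1},\qquad u_{i\to j}^{t+1}=\tanh\bigl(x_i^{t+1}-F(u^t_{j\to i})\bigr).
\end{gathered}
\end{equation}
The field $h^t$ accounts for the absent edges. We fix $\theta_0\in(0,1)$ and impose three conditions:
\begin{enumerate}[(I)]
\item $|\theta|\le\theta_0$.
\item $d\theta^4\ge C_0$, where $C_0$ is a large constant depending only on $\theta_0$.
\item The initial messages and beliefs are i.i.d.\ and independent of $(G,\sigma)$. Their law is symmetric, does not depend on $n$, and is not concentrated at $0$.
\end{enumerate}

The accuracy of an estimator $\hat\sigma\in\{\pm1\}^n$ is
\[
\acc(\hat\sigma)=\frac12+\frac1{2n}\Bigl|\sum_i\sigma_i\hat\sigma_i\Bigr|.
\]
Consider the \emph{broadcast tree}: the root has a fair label, each vertex has a Poisson number of children with mean $d$, and each child copies the label of its parent with probability $(1+\theta)/2$. Let $M^k$ be the conditional mean of the root label given the tree and the labels at depth $k$. The limit
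\[
p_*=\frac12+\frac12\lim_{k\to\infty}\E|M^k|
\]
exists, and no estimator has asymptotic accuracy greater than $p_*$, see~\cite[Section~2]{MNS16}. Finally, let
\[
\tau_n=\min\Bigl\{t:\ \Bigl|\frac1n\sum_i\sigma_iu_i^t\Bigr|\ge\frac12\Bigr\}.
\]
We set $\sgn0=1$ and write ``w.h.p.'' for ``with probability tending to $1$ as $n\to\infty$''.

\begin{theorem}\label{thm:main}
For every $\theta_0\in(0,1)$ there is $C_0$ such that the following holds under conditions {\rm(I)--(III)}. W.h.p., the messages and beliefs converge exponentially fast, as $t\to\infty$, to a fixed point $u^\infty$ of~\eqref{eq:BP}, and
\begin{equation}\label{eq:time}
\frac{\log n}{\log\lambda}\le\tau_n\le\frac{\log n}{\log(\lambda/2)}.
\end{equation}
For every deterministic sequence of times $t_n\ge\log n$, including $t_n=\infty$,
\begin{equation}\label{eq:optimal}
\acc\bigl((\sgn u_i^{t_n})_{i\in[n]}\bigr)\stackrel{\Pp}{\to}p_*,\qquad n\to\infty.
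\end{equation}
\end{theorem}

{\noindent\bf Remarks:}
\begin{enumerate}
\item Condition (II) is~\eqref{eq:intro-cond}. Both signs of $a-b$ are allowed, and $|\theta|$ may be as small as a constant multiple of $d^{-1/4}$.
\item Condition (III) includes uniform messages, random signs, and perturbations of the trivial fixed point of any fixed size. The constant $C_0$ is the same for all of them.
\item The proof identifies the beliefs as well as their signs. Up to a global sign, they approximate the posterior means that one would compute knowing all the distant labels, see~\eqref{eq:oracle}.
\item The full strength of (II) is used only in~\eqref{eq:rho-gamma}, where the growth of our bound on the noise is compared with the growth of the signal.
\item The updates in~\eqref{eq:BP} are parallel. We make no claim about other update schedules.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

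Throughout, positive constants $c,C$ depend only on $\theta_0$, while $c_*,C_*$ may also depend on $a$, $b$, and the initial law. We enlarge $C_0$ whenever needed and take $n$ large. Conditions (I) and (II) give
\[
d\ge\lambda\ge\max(C_0,\sqrt d),\qquad |\theta|\le|F'|\le C|\theta|\ \text{ on }[-1,1].
\]

We will use the standard coupling of neighborhoods in $G$ with broadcast trees, see~\cite{MNS15}, \cite{BLM}. W.h.p.\ all degrees are at most $\log n$, so balls of radius $O(\sqrt{\log n})$ have $n^{o(1)}$ vertices. The labeled balls of such a radius around two given vertices are within total variation distance $n^{-1/2+o(1)}$ of two independent trees. Indeed, their exploration takes $n^{o(1)}$ steps, and each step has error $n^{-1/2+o(1)}$, mostly due to the imbalance of the labels. Let $f_i$ be a function of the ball around $i$, with its labels and initial messages, bounded by $n^{o(1)}$. Chebyshev's inequality gives
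\begin{equation}\label{eq:LLN}
\Pp\Bigl\{\Bigl|\frac1n\sum_if_i-\E_{\rm tree}f\Bigr|>n^{-1/5}\Bigr\}\le n^{-1/10+o(1)}.
\end{equation}

The argument has two parts. In the first one, we follow BP until nearly all beliefs are correct.

\begin{theorem}\label{thm:escape}
W.h.p., $\tau_n\ge\log n/\log\lambda$, and there are a sign $\iota$ and a time $1\le t_1\le\log n/\log(\lambda/2)$ such that
\begin{equation}\label{eq:ordered}
\frac1n\sum_i\bigl(1-\iota\sigma_iu_i^{t_1}\bigr)\le d^{-100}.
\end{equation}
\end{theorem}

The second part concerns arbitrary solutions of~\eqref{eq:BP}. Let $M_i^k$ be the belief of $i$ after $k$ steps of~\eqref{eq:BP} with the field replaced by $0$, started from $u^0_{j\to l}=\sigma_j$. If the ball of radius $k$ around $i$ is a tree, then Bayes' formula shows that $M_i^k$ is the variable $M^k$ evaluated on this tree.

\begin{theorem}\label{thm:trap}
Let $\vartheta=\theta_0^{1/4}$. W.h.p., \eqref{eq:BP} has a fixed point $u^*$ such that every solution satisfying~\eqref{eq:ordered} with $\iota=1$ and some $t_1\ge1$ converges to $u^*$ exponentially fast, and
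\[
\frac1n\sum_i|u_i^t-u_i^*|\le C_*\vartheta^{\,t-t_1-\frac12\log n},\qquad t\ge t_1.
\]
For each fixed $k\geq1$, w.h.p.\ $\frac1n\sum_i|u_i^*-M_i^k|\le C_*\vartheta^k$, with $C_*$ independent of $k$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equations~\eqref{eq:BP} are odd, so the two theorems imply~\eqref{eq:time} and convergence to $u^\infty=\iota u^*$. We may assume that $\log(\lambda/2)\ge10$. Then for each fixed $k$, w.h.p.,
\begin{equation}\label{eq:oracle}
\sup_{t\ge\log n}\frac1n\sum_i|u_i^t-\iota M_i^k|\le C_*\vartheta^k.
\end{equation}

It remains to pass to signs. Let $\hat\sigma\in\{\pm1\}^n$ be any function of $G$ and the initial values. Condition on $G$, on the initial values, and on the labels at distance at least $k$ from $i$. The conditional law of the other labels is proportional to
\[
\prod_{\{j,l\}\in G}(1+\theta\sigma_j\sigma_l)\prod_{\{j,l\}\notin G}\Bigl(1-\frac dn(1+\theta\sigma_j\sigma_l)\Bigr).
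\]
The size of the ball is tight and $\sum_j\sigma_j=o_\Pp(n)$. Hence the second product varies only by a factor $1+o_\Pp(1)$ as these labels vary. The ball is a tree w.h.p., so the conditional mean of $\sigma_i$ is $M_i^k+o_\Pp(1)$. If $j$ is at distance more than $2k$ from $i$, then $\sigma_j-M_j^k$ is determined by the conditioning. Expanding the square, we obtain
\[
\E\Bigl(\frac1n\sum_i(\sigma_i-M_i^k)\hat\sigma_i\Bigr)^2\to0.
\]
Take $\hat\sigma_i=\sgn u_i^{t_n}$. Then $|M_i^k|-2|u_i^{t_n}-\iota M_i^k|\le\iota M_i^k\hat\sigma_i\le|M_i^k|$. By~\eqref{eq:LLN} and~\eqref{eq:oracle}, w.h.p.\ $\frac\iota n\sum_i\sigma_i\hat\sigma_i$ is within $C_*\vartheta^k$ of $\E|M^k|$. Letting $k\to\infty$ proves~\eqref{eq:optimal}.
\end{proof}

\section{The linearized system}\label{sec:linear}

Let $m$ be a probability measure on $\{\pm1\}\times[-1,1]$. We denote points of this space by $(\sigma,u)$ and integrals by $m(g)$. For $s=\pm1$, take a Poisson point process $\{(\sigma_j,u_j)\}$ with intensity $(1+\theta s\sigma)\,d\cdot m$, and set
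\[
X_{m,s}=\sum_jF(u_j)-d\theta\,m(u).
\]
Density evolution maps $m$ to the law $Tm$ of $(s,\tanh X_{m,s})$, where $s$ is a fair sign. We have
\begin{equation}\label{eq:mean}
\E X_{m,s}=d\theta\beta\bigl(s\Sigma(m)+H(m)\bigr),\qquad
\Sigma(m)=\frac{m(\sigma F(u))}{\beta},\quad H(m)=\frac{m(F(u)-\theta u)}{\theta\beta}.
\end{equation}
The functional $\Sigma$ measures the signal, and $H$ measures a bias common to both communities.

Let $\mu_0$ be the law of $(\sigma_1,u_1^0)$ and $\mu_t=T^t\mu_0$. Each $\mu_t$ is the product of a fair sign and a symmetric law, so $\Sigma(\mu_t)=H(\mu_t)=0$. This is the uninformative orbit.

With $r=\theta_0^{-1/2}>1$, we define a norm on signed measures by
\[
\|\delta\|=\sum_{s=\pm1}\sum_{p\ge0}r^{-p}\bigl|\delta(\one_{\sigma=s}u^p)\bigr|.
\]
If $\phi(\sigma,u)$ is holomorphic in $u$ near the disc $|u|\le r$, then Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
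|\delta(\phi)|\le\|\delta\|\max_{\sigma,\,|u|\le r}|\phi(\sigma,u)|.
\end{equation}
In particular, $|\Sigma(\delta)|+|H(\delta)|\le C\|\delta\|$.

For smooth $g$, put $\bar g_s(v)=\E g(\tanh(X_{m,s}+v))$. Differentiating the Poisson expectation in the intensity, we find the derivative of $T$ along a segment with direction $\delta$:
\begin{equation}\label{eq:DT}
(DT(m)\delta)\bigl(\one_{\sigma=s}g(u)\bigr)=\frac d2\,\delta\Bigl((1+\theta s\sigma)\bigl[\bar g_s(F(u))-\bar g_s(0)\bigr]-\theta u\,\bar g_s'(0)\Bigr).
\end{equation}
The function $F$ maps the disc $|u|\le r$ into the convex set $\mathcal V=\{|v|\le C|\theta|,\ |\operatorname{Im}v|\le\pi/4\}$. In the strip $|\operatorname{Im}z|\le\pi/4$ we have $|\tanh z|\le1$ and
\begin{equation}\label{eq:strip}
|(\tanh^p)'(z)|+|(\tanh^p)''(z)|\le Cp^2e^{-2|\operatorname{Re}z|}.
\end{equation}
By \eqref{eq:cauchy}--\eqref{eq:strip}, $T$ is Lipschitz in $\|\cdot\|$ with a constant $C_*$.

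A sharper description of $DT$ is possible on the following convex set. For $\eps\in(0,1)$, let $\Rc_\eps$ consist of the probability measures $m$ such that
\begin{enumerate}
\item[(R1)] $|m(\sigma)|+m(1-u^2)\le\lambda^{-1/4}$;
\item[(R2)] $m(1-\cos(yF(u)))\ge\lambda^{-3/4}$ whenever $1/|\beta|\le y\le1/\eps$;
\item[(R3)] $\sqrt\lambda\,(|\Sigma(m)|+|H(m)|)\le\eps$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
There is $c_0=c_0(\theta_0)\in(0,1/2]$ such that the following holds if $\lambda$ is large enough, depending on $\theta_0$ and $\eps$.
\begin{enumerate}[\rm(a)]
\item If $m(u^2)\ge c_0$, then $c\lambda\le\Var X_{m,s}\le C\lambda$. The distribution function of $X_{m,s}$ is within $C\lambda^{-1/2}$ of the Gaussian one with the same mean and variance. Moreover,
\begin{equation}\label{eq:conc}
\sup_x\Pp\{|X_{m,s}-x|\le1\}\le C\lambda^{-1/2},\qquad Tm(1-u^2)\le C\lambda^{-1/2}.
\end{equation}
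\item If $m$ also satisfies {\rm(R3)}, then $Tm$ satisfies {\rm(R2)} with $2\lambda^{-3/4}$ on the right.
\item There is $t_0\ge1$, depending on the initial law but not on $n$, such that $\mu_t(u^2)\ge c_0$ for $t\ge t_0-1$. Consequently, $\mu_t\in\Rc_\eps$ for $t\ge t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the first claim of (c). Let $y=1/\max(1,\artanh\theta_0)$. Since $1-\cos(yx)\le C\tanh^2x$,
\[
C\mu_{t+1}(u^2)\ge1-\exp\bigl(-d\,\mu_t(1-\cos(yF))\bigr)\ge1-e^{-c\lambda\mu_t(u^2)}.
\]
So $\mu_{t+1}(u^2)\ge c_0\min(1,\lambda\mu_t(u^2))$ for a suitable $c_0$. The claim follows when $c_0\lambda\ge2$.

In (a), the variance equals $d\cdot m((1+\theta s\sigma)F^2)$ and the jumps are bounded by $|\beta|\le C$. The Berry--Esseen theorem gives the Gaussian approximation, and~\eqref{eq:conc} follows from it.

Under (R3), $|\E X_{m,s}|\le C\sqrt\lambda$. By (a), there is $C_1=C_1(\theta_0)$ such that each interval of length $C_1$ in $[-\sqrt\lambda,\sqrt\lambda]$ contains $X_{m,s}$ with probability at least $c\lambda^{-1/2}$. Choose $x_0=x_0(\theta_0,\eps)>0$ with $|\beta-F(\tanh x_0)|\le\eps$. Let $I=[x_0,x_0+C_1]$ and $I'=I+2C_1$. For $y$ as in (R2), $x\in I$, and $x'\in I'$,
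\[
c_\eps\le y\,|F(\tanh x)-F(\tanh x')|\le1,
\]
where $c_\eps>0$ depends only on $\theta_0,\eps$. Therefore, throughout one of the two intervals, $yF(\tanh x)$ stays at distance at least $c_\eps/2$ from $2\pi\mathbb Z$. This gives $Tm(1-\cos(yF))\ge cc_\eps^2\lambda^{-1/2}$ and proves (b). The last claim of (c) follows from (a) and (b).
\end{proof}

Let $e_1$ and $e_2$ be the signed measures assigning to each point $(\sigma,u)\in\{\pm1\}^2$ the masses $\sigma u/4$ and $u/4$, respectively. Then $\|e_1\|,\|e_2\|\le C$, and
\begin{equation}\label{eq:eigen}
\Sigma(e_1)=1,\qquad\Sigma(e_2)=H(e_1)=0,\qquad|H(e_2)|=\frac{|\beta-\theta|}{\theta\beta}\le\theta_0.
\end{equation}
The inequality follows from the power series of $\artanh$. We define
\[
A\delta=\Sigma(\delta)e_1+H(\delta)e_2,\qquad\gamma=\sqrt{2\lambda/\pi}.
\]
By~\eqref{eq:eigen}, the signal $e_1$ is the leading eigendirection of $A$.

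\begin{proposition}\label{prop:linear}
For every $\eta>0$ there are $\eps$ and $\lambda_0$, depending only on $\theta_0$ and $\eta$, such that for $\lambda\ge\lambda_0$ and $m\in\Rc_\eps$,
\[
\|DT(m)\delta-\gamma A\delta\|\le\eta\gamma\|\delta\|.
\]
\end{proposition}

\begin{proof}
We first prove a local limit theorem, by the smoothing method of~\cite{Stone}. Fix $p\geq1$, and let $f(x)$ be the first or second derivative of $\tanh^p(x+v)$, where $v\in\mathcal V$. Write $X=X_{m,s}$. We claim that
\begin{equation}\label{eq:LLT}
\limsup_{\lambda\to\infty}\,\sup\Bigl|\sqrt{2\pi d\beta^2}\,\E f(X)-\int_{\mathbb R} f(x)\,dx\Bigr|\le C_p\eps,
\end{equation}
where the supremum is over $\theta$, $v$, $s$, and $m\in\Rc_\eps$.

Let $f_\eps$ be the convolution of $f$ with $\eps^{-1}\psi(\cdot/\eps)$, where $\psi$ is a Schwartz function with integral $1$ and Fourier transform supported in $[-1,1]$. Then $|f-f_\eps|\le C_p\eps/(1+x^2)$. By~\eqref{eq:conc}, replacing $f$ with $f_\eps$ in~\eqref{eq:LLT} costs at most $C_p\eps$. If $\varphi$ is the characteristic function of $X$, then
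\[
\E f_\eps(X)=\frac1{2\pi}\int_{-1/\eps}^{1/\eps}\widehat{f_\eps}(y)\varphi(y)\,dy.
\]
For $|y|\le1/|\beta|$, (R1) gives $|\varphi(y)|\le e^{-c\lambda y^2}$. On the rest of the interval, (R2) gives $|\varphi(y)|\le e^{-c\lambda^{1/4}}$. Finally, by (R1), (R3), and~\eqref{eq:mean},
\[
\varphi\bigl(w/\sqrt{d\beta^2}\bigr)=\exp\Bigl(i\alpha w-\frac{w^2}2+O\bigl(\lambda^{-1/4}w^2+d^{-1/2}|w|^3\bigr)\Bigr),\qquad|\alpha|\le\eps.
\]
Dominated convergence yields $\sqrt{2\pi d\beta^2}\,\E f_\eps(X)=e^{-\alpha^2/2}\int f+o(1)$, which proves~\eqref{eq:LLT}.

The integral of $f$ is $1-(-1)^p$ for the first derivative and $0$ for the second. So for $g=u^p$,
\[
\Bigl|\bar g_s'(0)-\frac{1-(-1)^p}{\sqrt{2\pi d\beta^2}}\Bigr|+\max_{\mathcal V}|\bar g_s''|\le\frac{\eta_p}{\sqrt\lambda}.
\]
Here $\eta_p\le Cp^2$ by~\eqref{eq:strip} and~\eqref{eq:conc}. By~\eqref{eq:LLT}, we can make $\sum_pr^{-p}\eta_p$ arbitrarily small by choosing first $\eps$ and then $\lambda_0$. Taylor's formula in~\eqref{eq:DT}, together with~\eqref{eq:cauchy}, gives
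\begin{align*}
(DT(m)\delta)(\one_{\sigma=s}u^p)&=\frac{d\theta\beta}2\,\bar g_s'(0)\bigl(s\Sigma(\delta)+H(\delta)\bigr)+O\bigl(\sqrt\lambda\,\eta_p\|\delta\|\bigr)\\
&=\gamma(A\delta)(\one_{\sigma=s}u^p)+O\bigl(\gamma\eta_p\|\delta\|\bigr).
\end{align*}
Both sides vanish for $p=0$. It remains to sum over $s$ and $p$.
\end{proof}

We will also need the response of the tree to a weak initial signal. Put
\begin{equation}\label{eq:Gamma}
\nu_t=\frac{\partial}{\partial\alpha}\Big|_{\alpha=0}T^t\bigl((1+\alpha\sigma u)\mu_0\bigr),\qquad\Gamma_t=\Sigma(\nu_t).
\end{equation}

\begin{lemma}\label{lem:Gamma}
For $\eta$ small and $\lambda$ large depending on $\theta_0,\eta$, we have $\Gamma_t\ge c_*((1-C\eta)\gamma)^t$ for all $t$.
\end{lemma}

\begin{proof}
Write $\hat\nu_t(g)=\nu_t(\sigma g(u))$. At $m=\mu_t$, the function $\bar g_s=\bar g$ does not depend on $s$. Induction in~\eqref{eq:DT} shows that the $u$-marginal of $\nu_t$ vanishes, and that
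\[
\hat\nu_0(g)=\mu_0(ug(u)),\qquad\hat\nu_{t+1}(g)=\hat\nu_t\bigl(d\theta[\bar g(F(u))-\bar g(0)]\bigr).
\]
If $g$ is strictly increasing, then so is $\theta\bar g(F(u))$, for either sign of $\theta$. Hence $\hat\nu_t(g)>0$ for such $g$. Applying this to $F/\beta$ and to $CpF/\beta\pm u^p$, and using $\hat\nu_t(1)=0$, we get $\Gamma_t>0$ and $\|\nu_t\|\le C\Gamma_t$. Proposition~\ref{prop:linear} now gives $\Gamma_{t+1}\ge(1-C\eta)\gamma\Gamma_t$ for $t\ge t_0$.
\end{proof}

\section{The noise}\label{sec:noise}

Let $m_t$ be the empirical distribution of the pairs $(\sigma_i,u_i^t)$, and let $\xi_t=m_{t+1}-Tm_t$.

\begin{proposition}\label{prop:noise}
There is $C$ such that, with $\rho=C\sqrt d$, w.h.p.
\[
\max_{t\le t_0}\|m_t-\mu_t\|\le\frac{\log^4n}{\sqrt n},\qquad\|\xi_t\|\le\rho^{t/2}\,\frac{\log^4n}{\sqrt n}\quad\text{for all }1\le t\le\log n.
\]
\end{proposition}

We begin with an estimate saying that a belief is rarely sensitive to its inputs.

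\begin{lemma}\label{lem:LO}
Let $I_k$ be finitely many independent Bernoulli variables with means $p_k\le1/2$. Let $v_k\in[-1,1]$, $h\in\mathbb R$, and $z,z_k\ge0$ be constants, and suppose that $\sum_{k:|v_k|\ge1/4}p_k\ge(1-\theta_0)d/8$. Put $X=\sum_kI_kF(v_k)-h$ and $Z=z+\sum_kI_kz_k$. Then
\[
\Pp\{|X|\le1\}\le\frac C{\sqrt\lambda},\qquad\E\bigl[\tanh(X+Z)-\tanh(X-Z)\bigr]\le\frac{C\,\E Z}{\sqrt\lambda}.
\]
\end{lemma}

\begin{proof}
Write $I_k=I_k'I_k''$, with independent Bernoulli factors of means $2p_k$ and $1/2$. Let $Z'=z+\sum_kI_k'z_k\ge Z$ and $N=\sum_{k:|v_k|\ge1/4}I_k'$. Given $I'$, the sum $X$ contains $N$ fair Bernoulli terms with coefficients of size at least $|\theta|/4$. The Littlewood--Offord inequality~\cite{Erdos} says that such a sum falls in a given open interval of length $|\theta|/4$ with probability at most $2^{-N}\binom N{\lfloor N/2\rfloor}$. Therefore,
\[
\sup_v\E\bigl[\sech^2(X+v)\mid I'\bigr]\le\frac C{|\theta|\sqrt{1+N}}.
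\]
Next, $\E(1+N)^{-1}=\int_0^1\E x^N\,dx\le1/\E N\le C/d$. This proves the first claim. For the second, integrate the last display over $|v|\le Z'$. Since $Z'$ and $N$ both increase with $I'$, Harris' inequality gives $\E[Z'(1+N)^{-1/2}]\le\E Z'\,\E(1+N)^{-1/2}\le C\,\E Z/\sqrt d$.
\end{proof}

For $R\subset[n]$, let $G_R$ be $G$ with all edges touching $R$ removed. Let $S\supset R$. An \emph{$S$-orbit on $G_R$} is obtained by running~\eqref{eq:BP} on $G_R$ from the given initial values, with the following modification. At every time, the messages sent by each $i\in S$, and the term of $i$ in the sum defining $h^t$, are replaced by arbitrary numbers in $[-1,1]$. The beliefs $u_i^t=\tanh x_i^t$, $t\ge1$, are still computed from the incoming messages, also for $i\in S$.

Let $\omega_i^t(R,S)$ be the diameter of the set of values of $u_i^t$ over all $S$-orbits on $G_R$. It increases with $S$. We define
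\[
D_t(L)=\max\bigl\{\E\,\omega_i^t(R,S):\ R\subset S,\ |S|\le L,\ i\in S\setminus R\bigr\},
\]
where $R$, $S$, and $i$ are deterministic.

Let $\bar u^t(R)$, with field $\bar h^t(R)$, be the $R$-orbit on $G_R$ in which all the replaced values are $0$. We call it \emph{degenerate at time $t$} if fewer than $n/4$ vertices $k\notin R$ have $|\bar u_k^t(R)|\ge1/4$. Let $q_t(L)$ be the maximal probability of this event over $|R|\le L$. Sending the message $0$ has the same effect as removing the edge, so
\begin{equation}\label{eq:delete}
\E|u_k^t-\bar u_k^t(R)|\le D_t(|R|+1),\qquad k\notin R,\ t\ge1.
\end{equation}

In the rest of the section, $K=\lceil\log^2n\rceil$, $1\le L\le\log^6n$, and $L'=L+4K^2$.

\begin{lemma}\label{lem:pool}
Let $t\ge1$, $R\subset S$, and $o\in Q\subset S\setminus R$, where $|S|\le L+K$ and $|Q|\le K$. Put $R'=R\cup Q$ and
\[
X_o=\sum_{k\in\partial o\setminus R'}F(\bar u_k^t(R'))-\bar h^t(R'),\qquad\mathcal E=\E\sup|u_o^{t+1}-\tanh X_o|,
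\]
where the supremum is over all $S$-orbits on $G_R$. Then
\begin{align}
\mathcal E&\le C_*\bigl(D_t(L')+L'/n\bigr),\label{eq:crude}\\
\mathcal E&\le C\sqrt d\,D_t(L')+2q_t(L')+C_*L'/n.\label{eq:fine}
\end{align}
\end{lemma}

\begin{proof}
We generate the edges between $Q$ and $[n]\setminus R'$ in two rounds. First, each $j\in Q$ receives a \emph{pool} $P_j\subset[n]\setminus R'$, containing every vertex independently with probability $K/n$. The pools are independent of each other, of the labels, of the initial values, and of $G_{R'}$. Then $j$ is joined to $k\in P_j$ with probability $d(1+\theta\sigma_j\sigma_k)/K$. Set
\[
S'=S\cup\bigcup_{j\in Q}P_j,\qquad\omega_k=\omega_k^t(R',S').
\]
The variables $\omega_k$ do not depend on the second round.

We may discard the event that some pool has more than $2K$ elements, since its probability is at most $Ke^{-cK}$. Then $|S'|<L'$, and by the independence of the pools,
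\begin{equation}\label{eq:pool-mean}
\E[\omega_k\mid\text{pools}]\le D_t(L'),\qquad k\notin R'.
\end{equation}
With probability at least $1-C_*L'/n$, the vertex $o$ has in $G_R$ no neighbor in $S$ and no common neighbor with another vertex of $Q$. Assume this for the next paragraph.

Every $S$-orbit on $G_R$ induces an $S'$-orbit on $G_{R'}$. Indeed, the vertices outside $S'$ have the same neighbors in both graphs, and the vertices of $S'$ can copy their messages and their terms in the field from the original orbit. For a neighbor $k$ of $o$, the original message $u_{k\to o}^t$ equals the belief of $k$ in the induced orbit. Since $\bar u(R')$ is also an $S'$-orbit on $G_{R'}$, we obtain, for all $S$-orbits simultaneously,
\[
|x_o^{t+1}-X_o|\le Z:=C|\theta|\sum_{k\in\partial o\setminus R'}\omega_k+\frac{d|\theta|}n\Bigl(\sum_{k\notin S'}\omega_k+2L'\Bigr).
\]

It remains to bound the expectation of $\tanh(X_o+Z)-\tanh(X_o-Z)$. By~\eqref{eq:pool-mean},
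\[
\E[Z\mid\text{pools}]\le Cd|\theta|\bigl(D_t(L')+L'/n\bigr),
\]
which gives~\eqref{eq:crude}. Outside an event of probability $q_t(L')+e^{-cK}$, at least $K/8$ vertices $k\in P_o$ have $|\bar u_k^t(R')|\ge1/4$. In that case, Lemma~\ref{lem:LO} applies to the second round at $o$, conditionally on everything else. It gains the factor $C/\sqrt\lambda$. Since $d|\theta|/\sqrt\lambda=\sqrt d$, we obtain~\eqref{eq:fine}.
\end{proof}

\begin{lemma}\label{lem:cov}
For $t\ge1$, $\E\|\xi_t\|^2\le C_*\bigl(D_t(5K^2)+K^2/n\bigr)$.
\end{lemma}

\begin{proof}
Let $g=\one_{\sigma=s}u^p$. By exchangeability,
\[
\E\,\xi_t(g)^2\le\frac4n+\Bigl|\E\prod_{o=1,2}\bigl(g(\sigma_o,u_o^{t+1})-Tm_t(g)\bigr)\Bigr|.
\]
We use Lemma~\ref{lem:pool} with $R=\emptyset$ and $S=Q=\{1,2\}$. Let $\tilde m$ be the empirical distribution of $(\sigma_k,\bar u_k^t(Q))$, $k\ge3$. Coupling the Poisson samples vertex by vertex shows that
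\[
|Tm_t(g)-T\tilde m(g)|\le\frac{C_*(p+1)}n\Bigl(1+\sum_{k\ge3}|u_k^t-\bar u_k^t(Q)|\Bigr).
\]
By~\eqref{eq:delete} and~\eqref{eq:crude}, replacing $m_t$ with $\tilde m$ and $u_o^{t+1}$ with $\tanh X_o$ changes the expectation of the product by at most $C_*(p+1)(D_t(5K^2)+K^2/n)$.

Now condition on $G_Q$, the initial values, and $\sigma_3,\dots,\sigma_n$. The two new factors are independent. Each has conditional mean at most $C_*(p+1)/n$ in absolute value, by the Poisson approximation of the edge indicators. Summing over $s$ and $p$ with Minkowski's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
We first treat the bounded time interval $t\le t_0$. At time $1$, the belief of $i$ can be influenced only by a neighbor in $S$ or through $h^0$. So $D_1(L)\le C_*L/n$. The bound~\eqref{eq:crude} with $Q=\{o\}$ then gives $D_t(L)\le C_*L'/n$ for $t\le t_0$ and $L\le\frac12\log^6n$.

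We have $\E(h^0)^2\le C_*/n$. The pairs $(\sigma_i,\tanh\sum_{k\in\partial i}F(u_{k\to i}^0))$, $i=1,2$, are within total variation distance $C_*/n$ of two independent samples from $\mu_1$. Hence $\E\|m_t-\mu_t\|^2\le C_*/n$ for $t=0,1$. Lemma~\ref{lem:cov} and the Lipschitz property of $T$ imply
\begin{equation}\label{eq:start}
\E\|m_t-\mu_t\|^2\le C_*K^2/n,\qquad t\le t_0.
\end{equation}
This proves the first claim of the proposition.

By Lemma~\ref{lem:regular}, $\mu_{t_0}(u^2)\ge0.9$. If $\bar u(R)$ is degenerate at time $t_0$, then either $m_{t_0}(u^2)\le0.8$ or $\frac1n\sum_{k\notin R}|u_k^{t_0}-\bar u_k^{t_0}(R)|\ge0.2$. Thus \eqref{eq:delete}, \eqref{eq:start}, and Markov's inequality give $q_{t_0}(L)\le C_*L'/n$ for $L\le\frac13\log^6n$.

Next, we derive a recursion for $q_t$. Given $R$ with $|R|\le L$, fix a set $Q$ of $K$ vertices outside $R$ and let $S=R\cup Q$. Condition on the degeneracy of $\bar u(R)$ at time $t+1$. By exchangeability, the expected proportion of $o\in Q$ with $|\bar u_o^{t+1}(R)|\ge1/4$ is at most $1/3$. So with conditional probability at least $1/3$, this proportion is less than $1/2$. In that case, one of the following occurs:
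\begin{enumerate}[(i)]
\item $|X_o|\le1$ for at least $K/4$ vertices $o\in Q$;
\item $|\bar u_o^{t+1}(R)-\tanh X_o|\ge1/4$ for at least $K/4$ vertices $o\in Q$.
\end{enumerate}
We bound the unconditional probabilities of these events. Given the labels, the initial values, and $G_{R\cup Q}$, the variables $X_o$ are independent. By Lemma~\ref{lem:LO}, the probability of (i) is at most $q_t(L')+e^{-cK}$. Since $\bar u(R)$ is an $S$-orbit on $G_R$, the probability of (ii) is at most $16\mathcal E$.

We combine these bounds with~\eqref{eq:fine}, which also bounds $D_{t+1}(L)/2$ when $Q=\{o\}$. The result is
\[
D_{t+1}(L)+q_{t+1}(L)\le\rho\bigl(D_t(L')+q_t(L')\bigr)+C_*L'/n,\qquad\rho=C\sqrt d.
\]
In at most $\log n$ iterations, the argument $L=5K^2$ increases only to $O(\log^5n)$. Hence
\[
D_t(5K^2)\le C_*\rho^t\,\frac{\log^5n}n,\qquad1\le t\le\log n.
\]
Lemma~\ref{lem:cov}, Chebyshev's inequality, and a union bound over $t$ prove the second claim.
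\end{proof}

\section{The escape}\label{sec:escape}

In this section, we prove Theorem~\ref{thm:escape}. As in~\cite{BPG}, the escape is divided into a short initial stage, which produces a Gaussian signal, and a long stage in which that signal dominates the noise.

We first fix the constants. Let $\kappa=(1-\theta_0)/100$ and
\[
N(\delta)=|H(\delta)|+c_1\|\delta\|,
\]
where $c_1=c_1(\theta_0)>0$ satisfies $c_1\|e_1\|,c_1\|e_2\|\le\kappa/4$. Choose $\eta$ so small that $C\eta\le\kappa$ in Lemma~\ref{lem:Gamma}, and that $\|\delta'\|\le\eta\|\delta\|$ implies $N(\delta')+|\Sigma(\delta')|\le\kappa N(\delta)$. Take $\eps$ from Proposition~\ref{prop:linear}, and choose $C_0$ last. Since $\rho/\lambda=C/\sqrt{d\theta^4}$, condition (II) ensures that
\begin{equation}\label{eq:rho-gamma}
\sqrt\rho\le\gamma/2.
\end{equation}

We work on the event of Proposition~\ref{prop:noise}. Put $t_+=\log n/\log(\lambda/2)$. By~\eqref{eq:rho-gamma}, $\|\xi_t\|=o(1)$ uniformly in $1\le t\le t_+$. Let $\tau$ be the first time $t\ge t_0$ at which $m_t$ violates (R3). Induction based on Lemma~\ref{lem:regular} and~\eqref{eq:cauchy} shows that for $t_0\le t\le t_+$, the measure $m_t$ satisfies (R1), and that $m_t\in\Rc_\eps$ if also $t<\tau$.

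Let $\delta_t=m_t-\mu_t$. Since $\Rc_\eps$ is convex, Proposition~\ref{prop:linear} gives
\[
\delta_{t+1}=\gamma(A\delta_t+\delta_t')+\xi_t,\qquad\|\delta_t'\|\le\eta\|\delta_t\|,\qquad t_0\le t<\tau\wedge t_+.
\]
Write $s_t=|\Sigma(m_t)|=|\Sigma(\delta_t)|$ and $N_t=N(\delta_t)$. By~\eqref{eq:eigen},
\begin{align*}
|s_{t+1}-\gamma s_t|&\le\gamma\kappa N_t+C\|\xi_t\|,\\
N_{t+1}&\le\gamma\bigl((\theta_0+2\kappa)N_t+\kappa s_t/4\bigr)+C\|\xi_t\|.
\end{align*}
It follows that
\[
N_{t+1}-s_{t+1}/4\le(1-5\kappa)\gamma\,(N_t-s_t/4)+C\|\xi_t\|.
\]
We solve this inequality by variation of constants. By~\eqref{eq:rho-gamma}, the noise contributes a convergent geometric series. With $\zeta_t=((1-5\kappa)\gamma)^tn^{-1/2}\log^5n$, we obtain
\begin{equation}\label{eq:cone}
N_t\le s_t/4+\zeta_t,\qquad|s_{t+1}-\gamma s_t|\le\gamma(\kappa s_t+2\zeta_t).
\end{equation}
The first bound holds for $t_0\le t\le\tau\wedge t_+$, and the second for $t_0\le t<\tau\wedge t_+$. In particular,
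\begin{equation}\label{eq:upper}
\|\delta_t\|\le C_*((1+\kappa)\gamma)^tn^{-1/2}\log^5n,\qquad t\le\tau\wedge t_+.
\end{equation}
Since $(1+\kappa)^2\gamma^2<0.7\lambda$, the right-hand side is $o(1)$ for $t\le\log n/\log\lambda$. So both $\tau$ and $\tau_n$ exceed this time, which is the first claim of Theorem~\ref{thm:escape}.

\subsection{The initial stage}

\begin{lemma}\label{lem:seed}
Let $\ell=\lfloor\sqrt{\log n}\rfloor$. W.h.p., $s_\ell\ge((1-2\kappa)\gamma)^\ell n^{-1/2}$.
\end{lemma}

\begin{proof}
For $h\in\mathbb R^\ell$, let $y_i(h)$ be the belief of $i$ at time $\ell$ when the fields in~\eqref{eq:BP} are replaced by the coordinates of $h$. Put
\[
\Phi(h)=\frac1{n\beta}\sum_i\sigma_iF(y_i(h)).
\]
When all degrees are at most $\log n$, the first two derivatives of $y_i$ are bounded by $(C\log n)^{3\ell}=n^{o(1)}$, uniformly in $h$. On the tree, the root label is independent of the shape and of the initial messages. So~\eqref{eq:LLN}, applied with a cutoff on the degrees, shows that w.h.p.\ all first derivatives of $\Phi$ at $0$ are at most $n^{-1/5}$ in absolute value. By~\eqref{eq:upper}, the actual fields $h^0,\dots,h^{\ell-1}$ have size at most $n^{-1/2+o(1)}$. Taylor's formula gives, w.h.p.,
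\begin{equation}\label{eq:no-field}
|\Sigma(m_\ell)-\Phi(0)|\le n^{-2/3}.
\end{equation}

Next, we bound from below the variance $V$ of $\Phi(0)$ given $(G,\sigma)$. Let $\Xi=\sum_{k\to j}\sigma_ku^0_{k\to j}$, where the sum is over the directed edges of $G$. This variable is conditionally centered, and w.h.p.\ its conditional variance is at most $2dn$. The covariance $\E[\Phi(0)\Xi\mid G,\sigma]$ is an average of local functions whose tree expectation is
\[
\frac1\beta\,\E_{\rm tree}\Bigl[\sigma_oF(y_o(0))\sum_{v\text{ at depth }\ell}\sigma_vu_v^0\Bigr].
\]
Here $o$ is the root and $u_v^0$ is the initial message from $v$ to its parent. This is the derivative at $\alpha=0$ of $\E_{\rm tree}[\sigma_oF(y_o(0))]/\beta$ when each $u_v^0$ is reweighted by the density $1+\alpha\sigma_vu$. The reweighted law is invariant under $(\sigma,u)\mapsto(-\sigma,-u)$, so the field vanishes along its density evolution. By~\eqref{eq:Gamma}, the expectation equals $\Gamma_\ell$. The cutoff on the degrees changes it by $o(1)$.

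By~\eqref{eq:LLN}, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:Gamma}, w.h.p.
\[
\sqrt V\ge c_*((1-\kappa)\gamma)^\ell n^{-1/2}.
\]
We now use the following result of~\cite{BR}. Suppose that $n$ variables bounded by $1$ have a dependency graph of maximal degree at most $\Delta$, where $\Delta\ge1$, and that their sum has variance $v^2$. Then the standardized sum is within Kolmogorov distance $C(n\Delta^2/v^3)^{1/2}$ of the standard Gaussian law.

Given $(G,\sigma)$, the terms of $n\Phi(0)$ have a dependency graph joining vertices at distance at most $2\ell$. Thus w.h.p.\ $\Delta=n^{o(1)}$ and $v^2=n^2V\ge n$, so $\Phi(0)/\sqrt V$ is asymptotically Gaussian with variance $1$. Since $((1-2\kappa)\gamma)^\ell n^{-1/2}=o(\sqrt V)$, the lemma follows from~\eqref{eq:no-field}.
\end{proof}

\subsection{The exit from $\Rc_\eps$}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
The ratio of $\zeta_t$ to $((1-2\kappa)\gamma)^tn^{-1/2}$ tends to $0$ uniformly in $t\ge\ell$. So Lemma~\ref{lem:seed} and induction in~\eqref{eq:cone} give
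\[
s_t\ge((1-2\kappa)\gamma)^tn^{-1/2},\qquad|H(m_t)|\le N_t\le s_t/2,\qquad\ell\le t\le\tau\wedge t_+.
\]
We have $s_t\le1$ and $(1-2\kappa)^2\gamma^2>0.6\lambda$. Therefore, $\tau\le\log n/\log(0.6\lambda)\le t_+-2$.

Let $\iota=\sgn\Sigma(m_\tau)$. Both BP and $T$ commute with $u\mapsto-u$, so we may assume that $\iota=1$. Put $J(m)=\Sigma(m)-|H(m)|$. The violation of (R3) and the bound on $H$ imply $J(m_\tau)\ge\eps/(3\sqrt\lambda)$. We show that two more steps suffice.

Suppose that $m$ satisfies (R1) and $J(m)>0$, and let $b_s=\E[s\tanh X_{m,s}]$. By~\eqref{eq:mean}, $s\E X_{m,s}\ge\lambda J(m)$ for both $s$. The power series of $F$ gives $|F(u)-\beta u|\le C|\theta|^3(1-u^2)$. Hence, by~\eqref{eq:conc} and~\eqref{eq:eigen},
\[
J(Tm)\ge\frac{b_++b_-}2-\frac{|b_+-b_-|}2-\frac C{\sqrt\lambda}=\min_sb_s-\frac C{\sqrt\lambda}.
\]
For $m=m_\tau$, Lemma~\ref{lem:regular}(a) gives $b_s\ge c\eps-C\lambda^{-1/2}$. Since $\|\xi_\tau\|=o(1)$, we get $J(m_{\tau+1})\ge c\eps$.

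For $m=m_{\tau+1}$, the variable $sX_{m,s}$ thus has mean at least $c\eps\lambda$, variance at most $C\lambda$, and jumps bounded by $C$. Bernstein's inequality yields $1-b_s\le Ce^{-c\eps^2\lambda}$. Consequently,
\[
m_{\tau+2}(1-\sigma u)\le Ce^{-c\eps^2\lambda}+o(1)\le d^{-100},
\]
because $\lambda\ge\sqrt d$ is large. This is~\eqref{eq:ordered} with $t_1=\tau+2$.
\end{proof}

\section{The ordered phase}\label{sec:ordered}

In this section, we prove Theorem~\ref{thm:trap}. A vertex $i$ is called \emph{typical} if
\[
|\partial i|\le2d,\qquad\sgn(\theta)\,\sigma_i\sum_{k\in\partial i}\sigma_k\ge d|\theta|/2.
\]
Let $k_0=\lfloor\log n/(10\log d)\rfloor$, and let $\Omega_n$ be the event that
\begin{enumerate}[(i)]
\item $|\sum_i\sigma_i|\le n^{2/3}$, and at most $nd^{-100}$ vertices are atypical;
\item every set $U$ of at most $nd^{-10}$ vertices spans at most $2|U|$ edges;
\item every ball of radius $k_0$ contains at most one cycle.
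\end{enumerate}
This event holds w.h.p. For (i), use~\eqref{eq:LLN} and Bernstein's inequality, by which a vertex is atypical with probability at most $e^{-c\lambda}$. For (ii), the expected number of violating sets of size $k$ is at most $(Cd^2k/n)^k$. Property (iii) is the standard tangle-free property, see~\cite{BLM}. We work on $\Omega_n$.

\subsection{The core}

Starting from the atypical vertices, add one by one any vertex with at least four neighbors in the current set. Let $\Nc$ be the final set. Its complement is the \emph{core}. Each added vertex brings four new edges, so (ii) prevents the added vertices from ever outnumbering the atypical ones. Thus $|\Nc|\le2nd^{-100}$. The same count shows that at least half of the vertices of each connected component of $\Nc$ are atypical.

Given a solution of~\eqref{eq:BP}, we call $i$ \emph{right} at time $t\ge1$ if $\sigma_ix_i^t\ge20\log d$, and \emph{wrong} otherwise. Let $W_t$ be the set of wrong vertices in the core.

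\begin{lemma}\label{lem:core}
If $|W_t|\le nd^{-60}$, then $|W_{t+1}|\le|W_t|/20$.
\end{lemma}

\begin{proof}
The belief and the outgoing messages of a right vertex $k$ are within $Cd^{-40}$ of $\sigma_k$. In particular, $|h^t|\le1$. A typical vertex $i$ with at most $100$ wrong neighbors therefore has
\[
\sigma_ix_i^{t+1}\ge|\beta|\,d|\theta|/2-C\ge\lambda/2-C\ge20\log d.
\]
A core vertex is typical and has at most three neighbors in $\Nc$. So each vertex of $W_{t+1}$ has at least $98$ neighbors in $W_t$, and $W_{t+1}$ is empty if $W_t$ is. For every $W\subset W_{t+1}$ with $|W|\le|W_t|$, property (ii) gives $49|W|\le2(|W|+|W_t|)$. The claim follows.
\end{proof}

Put $w_i=1$ on $\Nc$ and $w_i=d^{-30}$ on the core. Let $\Pi_0(i)=1$ and
\[
\Pi_k(i)=\theta_0^k\sum w_{i_1}\cdots w_{i_k},
\]
where the sum is over nonbacktracking walks $i,i_1,\dots,i_k$.

\begin{lemma}\label{lem:walks}
W.h.p., there are numbers $Y_i$ such that $\frac1n\sum_iw_iY_i\le d^{-5}$ and $\Pi_k(i)\le\vartheta^{2k}Y_i$ for all $i$ and $k\ge0$.
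\end{lemma}

\begin{proof}
Call a connected set \emph{heavy} if at least a quarter of its vertices are atypical. Let $n_i$ be the largest size of a heavy set containing $i$, or $0$ if there is none. Denoting by $B_j(i)$ the ball of radius $j$ around $i$, set
\[
b_i=\sup_{j\ge0}(4d)^{-j}|B_j(i)|,\qquad Y_i=16d\,b_i(4d)^{n_i}.
\]

Consider a walk from $i$ for which exactly $j$ of $i_1,\dots,i_k$, counted with multiplicity, lie in the core. Its union with the components of $\Nc$ that it meets is a connected set with at most $j+1$ core vertices. This set is heavy if its size is at least $2j+2$. So the walk ends in $B_{n_i+2j+1}(i)$. For $k\le k_0$, (iii) implies that at most two nonbacktracking walks of length $k$ join $i$ to a given vertex. Therefore,
\begin{equation}\label{eq:short-walks}
\Pi_k(i)\le2\theta_0^kb_i\sum_{j\ge0}d^{-30j}(4d)^{n_i+2j+1}\le\theta_0^kY_i,\qquad k\le k_0.
\end{equation}

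Next, we estimate $Y_i$. On $\Omega_n$, a heavy set $U$ has size $k\le4nd^{-100}$ and spans at most $2k$ edges. So at least $k/8$ of its vertices are atypical and have at most $32$ neighbors in $U$. For each of them, the edges leaving $U$ violate the definition of a typical vertex with thresholds $2d-32$ and $d|\theta|/2+32$.

Fix $U$ and labels with $|\sum_j\sigma_j|\le n^{2/3}$. These violations are independent of each other and of the edges inside $U$, and each has probability at most $e^{-c\lambda}$. The expected number of subtrees of $G$ with $k$ vertices containing $i$ is at most $(2ed)^k$. Hence
\begin{equation}\label{eq:heavy}
\Pp(\{n_i=k\}\cap\Omega_n)\le(4ed)^ke^{-c\lambda k/8}\le e^{-c\lambda k/16},\qquad k\ge1.
\end{equation}
The balls are dominated by a branching process with $\mathrm{Bin}(n,2d/n)$ offspring. So $\E|B_j(i)|^p\le C_p(2d)^{jp}$ and $\E b_i^p\le C_p$ for every $p$.

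These bounds have two consequences. First, w.h.p.
\[
\max_iY_i\le n^{C\log d/\lambda}\le\theta_0^{-k_0/2},
\]
since $\lambda\ge\sqrt d$ is large. Thus $\max_i\Pi_{k_0}(i)\le\vartheta^{2k_0}$. Splitting walks gives $\Pi_{k+k_0}(i)\le\vartheta^{2k_0}\Pi_k(i)$, and~\eqref{eq:short-walks} implies $\Pi_k(i)\le\vartheta^{2k}Y_i$ for all $k$.

Second, $\E[Y_i^4;\Omega_n]\le Cd^4$. Define $Y_{i,j}\le Y_i$ using only radii and heavy sets of size at most $j$. The probability that $\Omega_n$ holds and $Y_{i,j}\ne Y_i$ is at most $C2^{-j}$. For fixed $j$, \eqref{eq:LLN} applies to the bounded local function $\min(Y_{i,j}^2,j)$, whose limiting mean is at most $Cd^2$. The fourth moment bound shows that on $\Omega_n$ it approximates $Y_i^2$ in $L^1$ as $j\to\infty$, uniformly in $n$. Hence w.h.p.\ $\frac1n\sum_iY_i^2\le Cd^2$. Since $\frac1n\sum_iw_i^2\le2d^{-60}$, the Cauchy--Schwarz inequality completes the proof.
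\end{proof}

\subsection{Convergence to the fixed point}

\begin{proof}[Proof of Theorem~\ref{thm:trap}]
Consider two solutions $u,\tilde u$ of~\eqref{eq:BP}, both having $W_t=\emptyset$ for all $t\ge1$. Let $\Delta_t=\frac1n\sum_i|u_i^t-\tilde u_i^t|$, so that their fields differ by at most $d\Delta_t$. Write $x_{i\to j}^t=\artanh u_{i\to j}^t$. The derivative of $F(\tanh x)$ is at most $\theta_0\min(1,C\sech^2x)$ in absolute value. Hence, for $t\ge1$,
\[
|F(u^t_{i\to j})-F(\tilde u^t_{i\to j})|\le\theta_0w_i|x^t_{i\to j}-\tilde x^t_{i\to j}|,\qquad|u_i^t-\tilde u_i^t|\le w_i|x_i^t-\tilde x_i^t|.
\]
At time $0$, the first difference is at most $2|\beta|\le C_*\theta_0w_i$. Iterating~\eqref{eq:BP} back to time $0$, we obtain
\begin{equation}\label{eq:unroll}
|x_i^t-\tilde x_i^t|\le d\sum_{j=0}^{t-1}\Pi_j(i)\Delta_{t-1-j}+C_*\Pi_t(i).
\end{equation}
The same bound holds for the messages sent by $i$. Multiplying by $w_i$, averaging, and using Lemma~\ref{lem:walks}, we get
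\[
\Delta_t\le d^{-4}\sum_{j=0}^{t-1}\vartheta^{2j}\Delta_{t-1-j}+C_*\vartheta^{2t}.
\]
Since $d$ is large, induction gives $\Delta_t\le C_*\vartheta^t$. By~\eqref{eq:unroll}, each coordinate of $u^t-\tilde u^t$ also decays exponentially.

Let $\tilde u$ be the solution started from the true labels, $\tilde u_i^0=\tilde u_{i\to j}^0=\sigma_i$. Every typical vertex is right at time $1$, so by Lemma~\ref{lem:core} this solution has $W_t=\emptyset$ for all $t\ge1$. Comparing it with its shift by one step, we see that it converges exponentially fast to a fixed point $u^*$, and that
\[
\frac1n\sum_i|\tilde u_i^k-u_i^*|\le C_*\vartheta^k.
\]
The variables $M^j$ are symmetric, so~\eqref{eq:LLN} gives $\frac1n\sum_iM_i^j\to0$ in probability for each fixed $j$. By induction on $k$, the first $k$ fields of $\tilde u$ tend to $0$ in probability, and so does $\frac1n\sum_i|\tilde u_i^k-M_i^k|$. This proves the last claim of the theorem.

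Finally, let $u$ satisfy~\eqref{eq:ordered} with $\iota=1$. A wrong vertex has $1-\sigma_iu_i^{t_1}\ge d^{-40}$, so $|W_{t_1}|\le nd^{-60}$. By Lemma~\ref{lem:core}, $W_t$ is empty for $t\ge t_1+\frac12\log n$. We restart $u$ at the first such time and compare it with $\tilde u$, which gives the remaining claims.
\end{proof}

\end{document}
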